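\documentclass[10pt]{article}

\usepackage[a4paper]{geometry}
\usepackage{indentfirst}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{\indent Theorem}
\newtheorem{lemma}{\indent Lemma}
\newtheorem{corollary}{\indent Corollary}
\newenvironment{myproof}[1][Proof]{\begin{proof}[\indent #1]}{\end{proof}}

\begin{document}

\title{\textbf{Translational Tiles in the Plane}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract} How much disorder can a single shape force upon its translational tilings of the plane? We show that every bounded measurable set which tiles the plane by translations admits a tiling made out of finitely many translated lattices, all of which share a nonzero vector. We show also that all of its minimal tilings are weakly periodic. De Dios Pont, Greb\'ik, Greenfeld, and Madrid recently obtained these conclusions for axis-parallel polygonal sets, and left open both the polygonal and the measurable case. It follows that the periodic tiling conjecture holds for bounded connected planar tiles, and that it is decidable whether a bounded semialgebraic set tiles the plane by translations. The proof begins by spelling out all tilings, locally, over one finite alphabet. This step works in every dimension. \end{abstract}

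\tableofcontents

\section{Introduction} \label{intro}

\subsection{Overview} \label{over}

Let $\Omega \subseteq \R^2$ be a bounded measurable set of positive area. A \emph{tiling} by $\Omega$ is a countable set $T \subseteq \R^2$ such that almost every point of the plane lies in exactly one of the translates $\Omega + t$ with $t \in T$. When a tiling exists, $\Omega$ is a \emph{tile}. We assume nothing else about $\Omega$. It may have infinitely many pieces, a boundary of positive area, or no interior at all.

A \emph{period} of a set is a nonzero translation which preserves it. A tiling is \emph{periodic} when it has two non-parallel periods. It is \emph{quasi-periodic} when it is a finite disjoint union of translated lattices, and \emph{weakly periodic} when it is a finite disjoint union of sets each of which has a period.

For example, take the grid of unit squares and slide its rows horizontally. Whatever we do, the result has the period $(1, 0)$. If we slide row $j$ by $j\sqrt{2}$ for even $j$ and by $j\sqrt{3}$ for odd $j$, the result is quasi-periodic but not periodic. It consists of two incommensurable lattices, each of which looks after its own system of horizontal strips.

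Could some cleverly designed tile force anything worse? Our main result says that it cannot. \emph{Every tile admits a quasi-periodic tiling with a period.} Furthermore, this tiling is either periodic or else organised into parallel strips, just as in the example. Along the way, we prove that every tiling has a weakly periodic limit of translates. The formal statements are Theorems \ref{mt} and \ref{wt} in Section \ref{smt}.

Three consequences follow. A connected tile always admits a periodic tiling. So does every tile which admits a tiling of finite local complexity. Finally, there is an algorithm which recognises the tiles among the bounded semialgebraic sets.

Our argument has a loose parallel in Beluhov's work \cite{Bel} on polygons with two lattice tilings. In order to pass from polyominoes to polygons, he proves a dichotomy: a solution to the tiling equations is either \emph{alphabetisable}, so that it can be written over a finite alphabet of shapes; or else an irrational rotation is present, and it forces the solution to be \emph{flat}.

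We have no boundary curve to read a word from, and so we work with the set $T$ instead. First we show that all tilings by $\Omega$ are locally sums of translates of finitely many fixed ``letters''. From this finiteness, we extract one linear recurrence satisfied by every tiling. The letters may still sit at irrational offsets from one another. We then show that irrationality forces flatness, which for us means that the tiles concerned cover a union of parallel lines.

\subsection{Structure of the Paper} \label{struct}

Section \ref{init} sets up the notation, proves three elementary lemmas, and states the main results. Section \ref{alph} constructs the alphabet and the recurrence, in $\R^d$ for all $d$.

The recurrence splits a tiling into finitely many weighted parts, each with a period. In Section \ref{rows}, we cut such a part into rows and study what the individual rows cover. Section \ref{weak} uses this to get rid of the weights, and so proves weak periodicity. In Section \ref{quasi}, we rebuild a weakly periodic tiling into a quasi-periodic one and find the common period.

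Section \ref{app} derives the three consequences, and Section \ref{further} poses some questions.

\subsection{Survey of Earlier Literature} \label{lit}

The periodic tiling conjecture \cite{LW} asserts that every translational tile admits a periodic tiling. It holds for bounded tiles of the line \cite{LM, KL, LW}. It fails in high dimensions \cite{GT2}, even for connected tiles \cite{GK}. Recent preprints give a counterexample in dimension three \cite{O} and show that translational tiling by one connected polycube is undecidable \cite{DL}.

In the plane, the conjecture holds for topological disks \cite{GBN, Ke}. Bhattacharya \cite{Bh} proved its analogue in $\Z^2$, and Greenfeld and Tao \cite{GT1} proved that all tilings of $\Z^2$ by one finite set are weakly periodic. De Dios Pont, Greb\'ik, Greenfeld, and Madrid \cite{DGGM1} carried both results over to polygonal sets with rational vertices.

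Closest to the present work is the sequel \cite{DGGM2}, on polygonal sets with axis-parallel edges and arbitrary real vertices. For such tiles, it shows that minimal tilings are weakly periodic; that a quasi-periodic tiling with a period exists; that a tiling of finite local complexity is weakly periodic and guarantees a periodic one; and that tileability is decidable for algebraic vertices. The method is rational approximation. The authors remark that it extends to edges of rational slope, except for the existence of the period. They leave open the extension to arbitrary polygonal sets and to bounded measurable sets.

We obtain the results just listed for all bounded measurable tiles, with decidability for the semialgebraic ones. The one exception is that we do not show a non-minimal tiling of finite local complexity to be weakly periodic. We also make no claim that a general tile admits a periodic tiling.

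From \cite{Bel} we take the terms ``alphabetisable'' and ``flat'', but none of the theorems. Several of our tools have other sources. Lemma \ref{dil} is the dilation argument of \cite{Ti, Bh, KS}, in the form given to it by Kari and Szabados. Lemma \ref{sparse} is a variant of the decomposition of sparse configurations by Herva and Kari \cite{HK}. Counting dimensions over almost invariant sets, as in Section \ref{rigid}, is a standard device in the theory of amenable group rings; see, e.g., \cite{E}. Lemma \ref{bundle} is related to the rational decomposition of torus tilings in \cite{GGRT}, and Lemma \ref{tame} plays the role of the slicing lemma of \cite{GT1}. The use of ergodic averages and polynomials modulo $1$ in Section \ref{weak} follows \cite{Bh}, though we exclude the equidistributed case by a different argument.

\section{Combs and Differences} \label{init}

Sections \ref{comb}--\ref{sp} take place in $\R^d$ and do not involve tilings. We return to the plane in Section \ref{smt}.

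\subsection{Combs} \label{comb}

We write $e(x) = e^{2\pi ix}$, and $B_R$ for the open ball of radius $R$ about the origin. The notation $|S|$ means cardinality for finite sets and Lebesgue measure otherwise.

Let $\tau_vg(x) = g(x - v)$ and $\Delta_v = \tau_v - 1$. An \emph{operator} is a finite sum $q = \sum_x q(x)\tau_x$, with integer coefficients unless we say otherwise. It \emph{annihilates} $g$ when $qg = 0$. A \emph{difference product} is an operator $\Delta_{v_1} \cdots \Delta_{v_m}$ with all $v_i$ nonzero. It is \emph{reduced} when the $v_i$ are pairwise linearly independent over $\Q$. Notice that they may still be parallel.

The operator $\Delta_v$ divides $\Delta_{kv}$ for all integers $k$. Furthermore, $\Delta_v^2g = 0$ implies $\Delta_vg = 0$ when $g$ is bounded. So, for the purpose of annihilating bounded functions, we can always make a difference product reduced by passing to multiples and deleting repeats.

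A \emph{comb} is a function $u$ on $\R^d$ with \[\|u\| = \sup_x \sum_{t \in x + [0, 1)^d} |u(t)| < \infty.\] Integer-valued combs are \emph{locally finite}, in the sense that their supports meet each bounded set in finitely many points. Given a function $f$ of bounded support, we write $f * u = \sum_t u(t)\tau_tf$.

We will use two kinds of such $f$. An \emph{integrable kernel} is a nonzero element of $L^1(\R^d)$ of bounded support, and equations involving it hold almost everywhere. A \emph{pointwise kernel} is any function of bounded support which is not identically zero, and equations involving it hold everywhere.

\begin{lemma} \label{ext} Let $f$ be a kernel of either kind, and let $u \neq 0$ be finitely supported. Then $f * u \neq 0$. When $d = 1$, it suffices for $u$ to be locally finite with support bounded on one side. \end{lemma}

\begin{myproof} Choose a nonzero linear functional $\lambda$, a point $t \in \supp u$, and $\varepsilon > 0$ so that $\lambda \le \lambda(t) - \varepsilon$ on the rest of $\supp u$. Let $s$ be the supremum of $\lambda$ over $\{f \neq 0\}$, or the essential supremum for an integrable kernel. In the half-space $\lambda > s + \lambda(t) - \varepsilon$, the function $f * u$ coincides with $u(t)\tau_tf$, which does not vanish there. \end{myproof}

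\subsection{Dilations} \label{dl}

Given an operator $q$, let $q^{(k)} = \sum_x q(x)\tau_{kx}$ and $\|q\|_1 = \sum_x |q(x)|$.

Consider a translation-invariant additive group of functions. A \emph{gauge} on it is a translation-invariant map $g \mapsto [g]$ into the nonnegative integers with $[g + g'] \le [g] + [g']$ and $[kg] = |k| \cdot [g]$ for all integers $k$. One example is the supremum norm on the bounded integer-valued functions.

\begin{lemma} \label{dil} Suppose that $[qg] = 0$, and let $r$ be a positive multiple of $(\|q\|_1[g])!$. Then $[q^{(k)}g] = 0$ for all positive $k \equiv 1 \pmod r$. Furthermore, if $x_0 \in \supp q$, then $[Dg] = 0$ with \[D = \prod_{x \in \supp q \setminus \{x_0\}} \Delta_{r(x - x_0)}.\] \end{lemma}

\begin{myproof} The functions of gauge zero are closed under sums and operators. Let $p > \|q\|_1[g]$ be a prime. Then $q^{(p)} = q^p + pq'$ for some operator $q'$, and so $[q^{(p)}g] = p[q'g]$. But also $[q^{(p)}g] < p$. Hence $[q^{(p)}g] = 0$. Since $\|q^{(p)}\|_1 \le \|q\|_1$, we can iterate this over the prime factors of $k$.

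Let $z_x = \tau_{r(x - x_0)}$. By the first part, $\sum_x q(x)\tau_xz_x^jg$ is of gauge zero for all $j \ge 0$. The same is then true of $\sum_x q(x)\tau_xP(z_x)g$, for every polynomial $P$ whose coefficients are operators. With $P(z) = \prod_{x \neq x_0} (z_x - z)$, this sum becomes $q(x_0)\tau_{x_0}Dg$. \end{myproof}

\subsection{Sparse Functions} \label{sp}

Let $\Gamma$ be a subgroup of $\R^d$ and let $y : \Gamma \to \R$ be additive. A function $U$ on $\Gamma$ is \emph{sparse} when the sums of $|U|$ over the bands $a \le y < a + 1$ are bounded uniformly in $a$. For example, every comb on $\R$ is sparse, with $y$ the identity.

\begin{lemma} \label{sparse} Suppose that the reduced product $\Delta_{w_1} \cdots \Delta_{w_s}$ annihilates the sparse function $U$, with $w_k \in \Gamma$ and $y(w_k) \neq 0$ for all $k$. Then the limits \[U_k(x) = \lim_{|j| \to \infty} U(x + jw_k)\] exist, and $U = U_1 + \cdots + U_s$. \end{lemma}

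Of course, $U_k$ has the period $w_k$. By Fatou's lemma, it is sparse with the same bound as $U$.

\begin{myproof} Fix a translation-invariant mean on $\Z$, and let $P_kg(x)$ be the mean of $j \mapsto g(x + jw_k)$. Then $P_k$ preserves sparseness and commutes with translations. Furthermore, $\Delta_{w_k}g = 0$ implies $(1 - P_k)g = 0$. Exchanging the factors one at a time, we get $(1 - P_s) \cdots (1 - P_1)U = 0$. Thus $U = V_1 + \cdots + V_s$, with $V_k$ sparse and of period $w_k$.

Let $\ell \neq k$. The points $x + jw_k$ are pairwise incongruent modulo $\Z w_\ell$. Moving them into a single band of width $|y(w_\ell)|$, we see that \[\sum_{j \in \Z} |V_\ell(x + jw_k)| < \infty. \tag{\textbf{S}}\] So $U(x + jw_k)$ tends to $V_k(x)$. \end{myproof}

\subsection{Statement of the Main Theorem} \label{smt}

We write $v \times w$ for the determinant of two plane vectors.

\begin{theorem} \label{mt} Every bounded measurable tile $\Omega \subseteq \R^2$ admits a tiling of the form \[T = \bigsqcup_{c = 1}^r T_c, \qquad T_c = F_c + \Z v + \Z w_c,\] where the sets $F_c$ are finite and $v \times w_1 = \cdots = v \times w_r \neq 0$. Furthermore, either $r = 1$ or else each set $\Omega + T_c$ is, up to measure zero, a union of lines parallel to $v$. \end{theorem}

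For the second statement, we need a topology. Define the \emph{overlap function} by \[K(z) = |\Omega \cap (\Omega + z)| \, / \, |\Omega|.\] It is continuous, even, nonnegative, and of bounded support, with $K(0) = 1$. Every tiling $T$ satisfies \[\sum_{t \in T} K(t - x) = 1 \qquad \text{for all $x \in \R^2$}. \tag{\textbf{K}}\]

So the distances between the points of a tiling are bounded below in terms of $\Omega$ alone. It follows that the tilings, viewed as counting measures with the vague topology, form a compact metrisable space $X$. The plane acts on $X$ by translation. A tiling is \emph{minimal} when its orbit closure has no proper nonempty closed invariant subset.

\begin{theorem} \label{wt} Let $\Omega \subseteq \R^2$ be a bounded measurable tile. With respect to every invariant Borel probability measure on $X$, almost every tiling is weakly periodic. Consequently, every orbit closure contains a weakly periodic tiling, and every minimal tiling is weakly periodic. \end{theorem}

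\section{Alphabetisability} \label{alph}

This section is devoted to the following result, in which $d$ is arbitrary.

\begin{theorem} \label{at} Let $f$ be an integrable kernel on $\R^d$, and let $n$ be a positive integer. Then some reduced difference product annihilates every integer comb $u$ such that $\|u\| \le n$ and $f * u$ is constant. \end{theorem}

For $d = 1$, this is essentially the structure theorem of \cite{LM, KL}, proved there by means of Cohen's idempotent theorem.

Section \ref{rigid} contains a dimension count which we will use twice. In Section \ref{square}, it lets us trade $f$ for a square-summable pointwise kernel. The new kernel yields an alphabet in Section \ref{letters}, and then the same count yields the annihilator.

\subsection{Rigid Spaces} \label{rigid}

Given a kernel $f$ of either kind, let $V_f$ be the space of all real locally finite $u$ with $f * u = 0$. It is translation-invariant.

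It is also \emph{rigid}, in the following sense. Let $b$ exceed the diameter of the support of $f$, and let $R > b$. If $u \in V_f$ vanishes on the \emph{collar} $B_R \setminus B_{R - b}$, then it vanishes on $B_R$. Indeed, the parts of $u$ inside and outside of the collar make contributions to $f * u$ with disjoint supports. So the inner part belongs to $V_f$ by itself, and Lemma \ref{ext} applies.

\begin{lemma} \label{rank} For every kernel $f$, there exists a radius $R$ with the following property. Given any finite $\cA \subseteq V_f$, we can find a finite $\Phi \subseteq B_R$ such that the restrictions to $\Phi$ of the functions $\tau_za$, with $a \in \cA$ and $z \in B_R$, span a space of dimension less than $|\Phi|/2$. \end{lemma}

The important point is that $R$ does not depend on $\cA$.

\begin{myproof} Choose $R$ so that the collar $C$ satisfies $|C| < |B_R|/4$. Let $S$ consist of the origin and all points of $B_{2R}$ in the supports of the elements of $\cA$. This set is finite. Let $\Psi$ be a box in the free abelian group generated by $S$, so large that $\Psi^+ = \Psi + S - S$ satisfies $|\Psi^+| \le 2|\Psi|$. Then \[\int |(\Psi^+ + x) \cap C| \, dx = |\Psi^+| \cdot |C| < \frac{1}{2}|\Psi| \cdot |B_R| = \frac{1}{2}\int |(\Psi + x) \cap B_R| \, dx.\] Hence, for some $x$, the sets $\Phi = (\Psi + x) \cap B_R$ and $\Phi' = (\Psi^+ + x) \cap C$ satisfy $|\Phi'| < |\Phi|/2$.

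Discard the functions $\tau_za$ which vanish on $\Phi$. Within $B_R$, each remaining one is supported in $z + S$. Since $z + S$ meets $\Psi + x$, it is contained in $\Psi^+ + x$. So a linear combination of the remaining functions which vanishes on $\Phi'$ must vanish on all of $C$. By rigidity, it vanishes on $\Phi$. The dimension in question is therefore at most $|\Phi'|$. \end{myproof}

\subsection{A Square-Summable Kernel} \label{square}

\begin{lemma} \label{rho} For every integrable kernel $f$, there exists a pointwise kernel $\rho$ such that $\sum_x \rho(x)^2 < \infty$ and $V_f \subseteq V_\rho$. \end{lemma}

\begin{myproof} Take $R$ as in Lemma \ref{rank}, and consider the real Hilbert space $\ell^2(B_{2R})$ with respect to counting measure. The elements of $V_f$ restrict to a subspace of it. We claim that this subspace is not dense.

Otherwise, some $u \in V_f$ is at squared distance less than $1/2$ from $\one_{\{0\}}$. Apply Lemma \ref{rank} with $\cA = \{u\}$. The matrix $M = (u(x - z))_{x, z \in \Phi}$ has rank less than $|\Phi|/2$. Since $I - M$ acts as the identity on the null space of $M$, the sum of the squares of its entries exceeds $|\Phi|/2$. On the other hand, each column contributes less than $1/2$ to this sum. This is a contradiction.

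So some nonzero $\rho' \in \ell^2(B_{2R})$ is orthogonal to all of $V_f$. By translation invariance, $\rho(x) = \rho'(-x)$ works. \end{myproof}

\subsection{The Alphabet} \label{letters}

Fix $\rho$ as in Lemma \ref{rho}, and let $\cU_n$ be the set of all integer combs $u \in V_\rho$ with $\|u\| \le n$.

\begin{lemma} \label{abc} For all $n$ and $R$, there exists a finite alphabet $\cA \subseteq V_\rho$ such that every $u \in \cU_n$ coincides on $B_R$ with a finite sum of functions $\tau_za$, with $a \in \cA$ and $z \in B_R$. \end{lemma}

A good picture to keep in mind is the grid with sliding rows. Its patches come in uncountably many shapes, but all of them are assembled out of translates of a single row.

\begin{myproof} Equip the integer combs with $\|u\| \le n$ with the topology of pointwise convergence. They form a closed subset of $\{-n, \ldots, n\}^{\R^d}$, which is compact by Tychonoff's theorem. (This is not the vague topology. Here, a point mass which keeps moving converges to zero, however little it moves.)

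For each $x$, the map $u \mapsto (\rho * u)(x)$ is continuous on this space. Indeed, $|\rho| > \varepsilon$ at only finitely many points, and all other points together contribute $O(\varepsilon n)$ since $\rho$ has bounded support. So $\cU_n$ is compact, and so is $\{u \in \cU_n : u(0) \neq 0\}$.

Each element $a$ of the latter set has the open neighbourhood consisting of all $u$ which agree with $a$ on the finite set $\supp a \cap B_{2R}$. Choose a finite subcover, and let $\cA_n$ be the set of the corresponding elements $a$.

Suppose that $u \in \cU_n$ is nonzero at some $z \in B_R$. Then, for some $a \in \cA_n$, it agrees with $\tau_za$ on $\supp \tau_za \cap B_R$. The comb $u - \tau_za$ belongs to $\cU_{2n}$, and its support within $B_R$ is strictly smaller than that of $u$. Repeat this with $\cA_{2n}$, then $\cA_{4n}$, and so on. The number of steps is at most some $s$ which depends only on $d$, $n$, and $R$. Thus $\cA = \cA_n \cup \cA_{2n} \cup \cdots \cup \cA_{2^sn}$ will do. \end{myproof}

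\begin{myproof}[Proof of Theorem \ref{at}] Replace $f$ with $\Delta_wf$ for some $w \neq 0$. This is still a kernel, by Lemma \ref{ext}, and the combs in question now belong to $V_f$. Take $\rho$ as in Lemma \ref{rho}, so that they belong to $\cU_n$. Next take $R$ as in Lemma \ref{rank} for the kernel $\rho$; then $\cA$ as in Lemma \ref{abc}; and finally $\Phi$ as in Lemma \ref{rank}.

The restrictions of the elements of $\cU_n$ to $\Phi$ are integer vectors which span a proper subspace of $\R^\Phi$. So some nonzero integer vector is orthogonal to all of them. In other words, some nonzero operator $q$ satisfies $qu(0) = 0$ for all $u \in \cU_n$. Since $\cU_n$ is translation-invariant, $q$ annihilates all of $\cU_n$. Apply Lemma \ref{dil} with the supremum norm and $r = (n\|q\|_1)!$, and reduce the resulting product. \end{myproof}

\section{Rows} \label{rows}

From now on, $\Omega$ is a planar tile and $f = \one_\Omega$. We examine combs with a given period $v$. After a linear change of coordinates, $v = (1, 0)$. We call the second coordinate $y(t)$ of a point its \emph{height}.

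Sections \ref{flat} and \ref{flatten} are about flatness. Section \ref{tm} describes the combs which arise from tilings, and Section \ref{env} draws from this description an inequality for later use.

\subsection{Flat Rows} \label{flat}

A \emph{row} of a comb with a horizontal period is its restriction to a horizontal line. A row $\mu$ is \emph{flat} when $f * \mu$ depends only on the height, and \emph{null} when $f * \mu = 0$. If all rows of a comb are flat, or all are null, then this remains so after we apply any operator.

For a row $\mu$ of height $y$ and period $v$, and for $n \in \Z$, let \[\widehat{\mu}(n) = \sum_{0 \le x < 1} \mu(x, y)e(-nx) \qquad \text{and} \qquad f_n(z) = \int f(x, z)e(-nx) \, dx.\] We call $\widehat{\mu}(0)$ the \emph{mass} of $\mu$. At height $z$, the $n$-th Fourier coefficient of $f * \mu$ equals $\widehat{\mu}(n)f_n(z - y)$. Let $\cF$ be the set of all nonzero integers $n$ such that $f_n \neq 0$ in $L^1(\R)$. Then $\mu$ is flat if and only if $\widehat{\mu}$ vanishes on $\cF$. Since $f_0 \neq 0$, it is null if and only if it is flat and of mass zero.

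A \emph{bundle} is the restriction of a row to a coset of $\Q v$. Our first instance of irrationality forcing flatness is that distinct bundles cannot help each other to be flat.

\begin{lemma} \label{bundle} Every bundle of a flat integer row is flat. \end{lemma}

\begin{myproof} Let $\osc(g)$ be the essential supremum of $|g(x, z) - g(x', z)|$ over all $x$, $x'$, $z$. This is a gauge on the bounded measurable integer-valued functions.

We can assume that our row $\mu$ has height zero. Write $f * \mu = qg$, where $g = f * \one_{\Z v}$ and the operator $q$ is one period of $\mu$. By Lemma \ref{dil}, there is an $r$ with $\widehat{\mu}((1 + jr)n) = 0$ for all $j \ge 0$ and $n \in \cF$. We may take $r$ to clear the denominators of all rational distances within $\supp \mu$.

Let $\mu_1$, $\ldots$, $\mu_s$ be the nonzero bundles, with $(x_c, 0) \in \supp \mu_c$. Then \[\sum_c \widehat{\mu_c}(n)e(-rnx_c)^j = 0 \qquad \text{for all $j \ge 0$ and $n \in \cF$}.\] The numbers $e(-rnx_c)$ are distinct because the differences of the $x_c$ are irrational. By Vandermonde's determinant, $\widehat{\mu_c}(n) = 0$ for all $c$. \end{myproof}

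\subsection{Flattening} \label{flatten}

We call a difference product \emph{transversal} when none of its vectors are parallel to $v$.

\begin{lemma} \label{cyl} Let $\psi$ be an integer comb of period $v$ such that $f * \psi$ depends only on the height. Then there is a transversal product $D$ such that all rows of $D\psi$ are flat. \end{lemma}

\begin{myproof} Choose $b > 0$ so that $|y| \le b$ on $\Omega$. View $\psi$ as a function on the cylinder $\R^2/\Z v$, and let $\psi^\circ$ be its restriction to $|y| \le 7b$. The support of $\psi^\circ$ is finite. It generates a group $A_0 \oplus A_1$, where $A_1$ is free abelian and $A_0$ is a subgroup of $\Q v/\Z v = \Q/\Z$ of some finite order $k$.

Let $\mathbb{F} = \Q(e(1/k))$. For each residue $a$ modulo $k$, define an element $\psi_a$ of the group ring $\mathbb{F}[A_1]$ by \[\psi_a(x) = \sum_{\theta \in A_0} \psi^\circ(x + \theta)e(-a\theta).\]

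Let the finite set $S \subseteq A_1$ contain all of their supports, and choose a box $\Psi \subseteq A_1$ with $|\Psi + S| \le 2|\Psi|$. For real $s$, consider the sets \[\{x \in \Psi : |y(x) - s| \le 5b\} \qquad \text{and} \qquad \{x \in \Psi + S : |y(x) - s| \le 2b\}.\] The integrals of their cardinalities over $s$ are $10b|\Psi|$ and at most $8b|\Psi|$. Fix an $s$ for which the first set is the larger one. Counting unknowns and equations, we find a nonzero $q_a \in \mathbb{F}[A_1]$, supported in the first set, such that $q_a\psi_a$ vanishes wherever $|y - s| \le 2b$.

Let $n \in \cF$ with $n \equiv a \pmod k$, and let $\sigma(y)$ be the $n$-th coefficient of the row of $q_a\psi$ at height $y$. When $|y - s| \le 2b$, only $\psi^\circ$ contributes to this row. So $\sigma(y)$ is the sum of $(q_a\psi_a)(x)e(-nx_1)$ over the points $x = (x_1, y)$ of $A_1$, which is zero.

However, $\sigma$ is locally finite and $f_n * \sigma = 0$, because $f * q_a\psi$ depends only on the height. The kernel $f_n$ is supported in $[-b, b]$, and $\sigma$ has a gap of length $4b$. So the parts of $\sigma$ on the two sides of the gap satisfy the same equation separately. By Lemma \ref{ext}, we get that $\sigma$ vanishes everywhere.

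Multiply together all Galois conjugates of all $q_a$, and clear the denominators. Since $\mathbb{F}[A_1]$ is an integral domain, the result $q \in \Z[A_1]$ is nonzero. It is a multiple of each $q_a$, and so all rows of $q\psi$ are flat.

The maximum of $\osc(f * \mu)$ over all rows $\mu$ is a gauge on the integer combs of period $v$. Lift $q$ to the plane and apply Lemma \ref{dil}. We obtain a difference product $D$ such that all rows of $D\psi$ are flat. None of its vectors lie in $\Q v$, as $A_1$ is torsion-free. A horizontal factor of $D$ therefore multiplies the $n$-th coefficient of each row by $e(-n\alpha) - 1$ with $\alpha$ irrational. This is nonzero for all $n \in \cF$, and so all such factors can be deleted. \end{myproof}

\subsection{Tame Combs} \label{tm}

A comb $\varphi$ of period $v$ is \emph{tame} when there is a transversal product $D$ such that $D\varphi$ is an integer comb all of whose rows are null.

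\begin{lemma} \label{tame} Let $T$ be a tiling, and let the reduced product $\Delta_{v_1} \cdots \Delta_{v_m}$ annihilate $u = \one_T$. Suppose that either
\begin{itemize}
\item[(a)] $\varphi(t) = \lim_{R \to \infty} R^{-1}\sum_{j = 1}^R u(t + jv_1)$ for all $t$; or
\item[(b)] $\varphi = \varphi_1$, where $u = \varphi_1 + \cdots + \varphi_m$ and each $\varphi_i$ is a comb of period $v_i$.
\end{itemize}
Then $\varphi$ is tame with respect to $v_1$. \end{lemma}

\begin{myproof} Let $v_1$ be horizontal. Let $I$ be the set of all $i$ with $v_i$ horizontal, say $v_i = \pm(a_i, 0)$ with $a_i > 0$. The $a_i$ are pairwise incommensurable. Set $D_0 = \Delta_{(0, 1)}\prod_{i \notin I} \Delta_{v_i}$. Lemma \ref{sparse}, applied on each horizontal line, gives \[D_0u = \sum_{i \in I} \psi_i, \qquad \psi_i(t) = \lim_{|j| \to \infty} D_0u(t + jv_i).\] Each $\psi_i$ is an integer comb of period $v_i$.

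We have $\sum_i f * \psi_i = D_0(f * u) = 0$. Along a horizontal line, the summands have pairwise incommensurable periods, and so no two of them share a nonzero frequency. Thus each $f * \psi_i$ depends only on the height. Apply Lemma \ref{cyl} to each $\psi_i$, after rescaling, and multiply the results. We get a transversal product $D_1$ such that all rows of all $D_1\psi_i$ are flat.

Suppose that a row $\mu$ of $D_1\psi_i$ has total weight $M \neq 0$ per period. The integer-valued function $f * \mu$ is then a translate of $Mf_0/a_i$. So $f_0$ takes its values in $\Q a_i$ almost everywhere. Since $f_0 \neq 0$, this can happen for at most one $i$. For all other $i$, the rows are null and $f * D_1\psi_i = 0$. As these functions sum to zero, the same equation holds for the exceptional index, too.

In particular, the masses of the rows of $D_1\psi_1$ form an integer comb $N$ on $\R$ with $f_0 * N = 0$. By Theorem \ref{at} with $d = 1$, some product $D_2$ of vertical differences annihilates $N$. Let $D = D_2D_1D_0$. Then \[\lim_{|j| \to \infty} Du(t + jv_1) = D_2D_1\psi_1(t),\] and the right-hand side is an integer comb with null rows.

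It remains to see that the left-hand side is $D\varphi(t)$. In case (a), this is clear. In case (b), we have $Du = \sum_{i \in I} D\varphi_i$, and the terms with $i \neq 1$ tend to zero along $v_1$ by (\textbf{S}). \end{myproof}

We now spell out what tameness says about $\varphi$ itself. Choose a $\Q$-linear subspace $\Gamma$ with $\R^2 = \Q v \oplus \Gamma$. The bundles of $\varphi$ are indexed by the points of $\Gamma$. Let $N(y)$ be the mass of the row at height $y$, and let \[U_n(x) = \sum_{\theta \in \Q/\Z} \varphi(x + \theta v)e(-n\theta) \qquad \text{for all $x \in \Gamma$}.\] These functions are sparse with respect to the height, uniformly in $n$. The $n$-th coefficient of the row at height $y$ is the sum of $e(-nx_1)U_n(x)$ over the points $x = (x_1, y)$ of $\Gamma$. So $N$ and the $U_n$ with $n \in \cF$ together determine $f * \varphi$.

\begin{lemma} \label{lines} Let $\varphi$ be tame. Then there are vectors $w_1$, $\ldots$, $w_s \in \Gamma$, pairwise independent over $\Q$, whose heights are positive and pairwise either equal or incommensurable, such that \begin{align*} U_n &= \sum_k U_{n, k}, & U_{n, k}(x) &= \lim_{|j| \to \infty} U_n(x + jw_k) \qquad \text{for all $n \in \cF$};\\ N &= \sum_\eta N_\eta, & N_\eta(y) &= \lim_{|j| \to \infty} N(y + j\eta), \end{align*} where $\eta$ ranges over the distinct heights of the $w_k$. Given any vector $w$ of positive height, we can also arrange that $w_1$ is congruent modulo $\Z v$ to a positive integer multiple of $w$. \end{lemma}

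\begin{myproof} Take $D$ as in the definition of tameness, and append the factor $\Delta_w$. Replace the vectors with integer multiples so that all heights become positive and commensurable heights become equal. Multiply them by one more positive integer so that they all lie in $\Gamma + \Z v$. Then discard their components in $\Z v$, which does not affect $D\varphi$. Any two of the vectors are now either equal or independent over $\Q$.

The rows of $D\varphi$ are integer and null. So the product of the $\Delta_{y(w_k)}$ annihilates $N$. By Lemma \ref{bundle}, also $D$ annihilates $U_n$ for all $n \in \cF$. Delete the repeated factors and apply Lemma \ref{sparse}. \end{myproof}

\subsection{Overlaps Within a Row} \label{env}

Given a nonnegative comb $\varphi$, let \[K_v\varphi(t) = \sum_{z \in \R v} K(z)\varphi(t + z).\] When $\varphi = \one_T$, this is the fraction of $\Omega + t$ covered by the tiles positioned on the line $t + \R v$. Clearly, $\varphi \le K_v\varphi$. For tame combs, even the \emph{average} of the right-hand side bounds the \emph{peaks} of the left-hand side:

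\begin{lemma} \label{peak} Let $\varphi \ge 0$ be tame with respect to $v$, and let $w$ not be parallel to $v$. Then some positive integer multiple $w'$ of $w$ satisfies \[\limsup_{j \to \infty} \varphi(t + jw') \le \lim_{R \to \infty} \frac{1}{R}\sum_{j = 1}^R K_v\varphi(t + jw') \qquad \text{for all $t$}.\] \end{lemma}

\begin{myproof} Choose the coordinates so that $y(w) > 0$. Apply Lemma \ref{lines}, with $w_1 \equiv w'$ modulo $\Z v$ and $\eta = y(w_1)$. The same vectors serve for all translates of $\varphi$, and so we may assume $t = 0$.

The function $x \mapsto \sum_{k \in \Z} K(x + k, 0)$ is continuous and of period $1$. Its Fourier coefficients are $\kappa_n = \|f_n\|_2^2/|\Omega|$. They are even in $n$, nonnegative, summable by Parseval's identity, and supported in $\cF \cup \{0\}$. Let $\Gamma_0$ consist of the points of $\Gamma$ of height zero. For $Z \subseteq \Gamma_0$, define \begin{align*} h_Z(j) &= \kappa_0N(j\eta) + \sum_{n \in \cF} \kappa_n \sum_{x \in Z} e(-nx_1)U_n(x + jw_1),\\ h_Z &= \kappa_0N_\eta(0) + \sum_{n \in \cF} \kappa_n \sum_{x \in Z} e(-nx_1)U_{n, 1}(x). \end{align*} The inner sums converge absolutely, with a bound independent of $n$, $j$, and $Z$.

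Observe that $h_{\Gamma_0}(j) = K_v\varphi(jw')$. More generally, $h_Z(j)$ is the contribution to $K_v\varphi(jw')$ of the bundles at $Z + jw_1$, plus $\kappa_0$ times the mass of the other bundles in that row. Hence, $h_Z(j) \ge \varphi(jw')$ whenever $0 \in Z$.

When $Z$ is finite, $h_Z(j)$ tends to $h_Z$. So $\limsup_j \varphi(jw') \le h_Z$ for all finite $Z$ containing $0$. Letting $Z$ grow, we obtain the same bound with $h_{\Gamma_0}$.

We are left to check that $h_{\Gamma_0}(j)$ has average $h_{\Gamma_0}$. Substitute $U_n = \sum_k U_{n, k}$. Since $N(j\eta)$ tends to $N_\eta(0)$, it suffices to show that \[\sum_{x \in \Gamma_0} e(-nx_1)U_{n, k}(x + jw_1)\] has average zero over $j$, for all $n \in \cF$ and $k \neq 1$.

If $y(w_k)/\eta$ is irrational, the points $x + jw_1$ with $x \in \Gamma_0$ and $j \in \Z$ are pairwise incongruent modulo $\Z w_k$. Our expression is then summable over $j$, just as in (\textbf{S}). Otherwise, $w_1 - w_k = (\alpha, 0)$ is a nonzero element of $\Gamma$, and so $\alpha$ is irrational. Our expression is then a constant multiple of $e(n\alpha j)$. \end{myproof}

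\section{Weak Periodicity} \label{weak}

We go on to prove Theorem \ref{wt}. By Theorem \ref{at}, one reduced product $\Delta_{v_1} \cdots \Delta_{v_m}$ annihilates $\one_T$ for all $T \in X$. Section \ref{typ} averages a typical tiling along these vectors. Section \ref{light} treats the points where the tiling is thin on all relevant lattices, and Section \ref{heavy} treats the remaining points.

\subsection{Typical Tilings} \label{typ}

Fix an invariant Borel probability measure $\mathbb{P}$ on $X$. Let $G$ be the group generated by the $v_i$, and let $Y = \{T \in X : T \cap G \neq \varnothing\}$. For Borel $B \subseteq Y$, set \[\nu(B) = \int \#\{t \in [0, 1)^2 : T - t \in B\} \, d\mathbb{P}(T).\]

This is the usual Palm measure, extended from the tilings which contain the origin to their translates by $G$. It is $G$-invariant and $\sigma$-finite. If $\nu(B) = 0$, then almost every $T$ has no translates in $B$. If $\nu(B) < \infty$, then for almost every $T$ the set of all $t$ with $T - t \in B$ is locally finite.

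A function $g$ on $Y$ gives, for each $T \in X$, a function $g_T$ on the plane. We let $g_T(t) = g(T - t)$ when $t \in T + G$, and $g_T(t) = 0$ otherwise. Let $u(T) = \one_T(0)$. Then $u_T = \one_T$ and $u \in L^1(\nu) \cap L^2(\nu)$. We will derive countably many relations which hold almost everywhere on $Y$. After discarding one $G$-invariant null set, we may treat all of them as holding everywhere.

For $S \subseteq \{1, \ldots, m\}$, let $G_S$ be the group generated by the $v_i$ with $i \in S$. Let $E_S$ be the orthogonal projection onto the $G_S$-invariant functions in $L^2(\nu)$. By the mean ergodic theorem, $E_S$ is the limit of the averages over large boxes in $G_S$. Hence, it preserves nonnegativity, and $E_SE_{S'} = E_{S \cup S'}$.

Write $E_i = E_{\{i\}}$ and $\varphi_i = E_iu$, so that $0 \le \varphi_i \le 1$. By Birkhoff's theorem, $\varphi_i$ is also the pointwise average of $u$ along $v_i$. So, by Lemma \ref{tame}(a), the comb $(\varphi_i)_T$ is tame with respect to $v_i$ for almost every $T$.

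Since $\prod_i \Delta_{v_i}u = 0$, we have $\prod_i (1 - E_i)u = 0$. That is, \[u = \sum_i \varphi_i - \sum_{|S| \ge 2} (-1)^{|S|}E_Su. \tag{\textbf{E}}\]

If $G_S$ is not discrete, then $E_Su = 0$. Indeed, the rank of $G_S$ then exceeds the dimension of its real span. Since the points of a tiling are uniformly separated, they occupy a fraction $O(1/R)$ of any translate of a box of side $R$ in $G_S$.

\subsection{Light Points} \label{light}

Call $I \subseteq \{1, \ldots, m\}$ a \emph{family} when it is maximal subject to $G_I$ being a lattice. If $|S| \ge 2$ and $G_S$ is discrete, then $G_S$ is a lattice and $S$ is contained in some family $I$. In this case, $E_Iu$ is the average of finitely many translates of $E_Su$, and so $E_Su \le [G_I : G_S] \cdot E_Iu$.

Let $\beta = \sum_{|S| \ge 2} E_Su$, and for each family let $H_I = \{E_Iu > \varepsilon\}$. We fix $\varepsilon > 0$ so small that $\beta < 1/(3m + 1)$ outside of $H = \bigcup_I H_I$. The points of $H$ are \emph{heavy}, and all other points are \emph{light}.

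Each $H_I$ is $G_I$-invariant and of finite measure. If $S \not\subseteq I$, then $G_{S \cup I}$ is not discrete, and so $\int_{H_I} E_Su = \int_{H_I} E_{S \cup I}u = 0$. Thus \[E_Su = 0 \text{ on } H_I \qquad \text{whenever $S \not\subseteq I$}. \tag{\textbf{H}}\] In particular, the sets $H_I$ are pairwise disjoint.

\begin{lemma} \label{ll} The set $A_i = \{\varphi_i > 1/2\} \setminus H$ is invariant under $v_i$, and $u = \sum_i \one_{A_i}$ outside of $H$. \end{lemma}

\begin{myproof} If $i \in I$, then $H_I$ is invariant under $v_i$. Otherwise, $\varphi_i$ vanishes on $H_I$ by (\textbf{H}). This proves the first claim.

Since $u$ takes only the values $0$ and $1$, from (\textbf{E}) we get \[u + \varphi_i - 2u\varphi_i = |u - \varphi_i| \le \sum_{j \neq i} \varphi_j + \beta.\] Apply $E_i$. On the right, $\sum_{j \neq i} E_i\varphi_j \le \beta$ and $E_i\beta \le 2\beta$. So $2\varphi_i(1 - \varphi_i) \le 3\beta$, and $\varphi_i$ is within $3\beta$ of $\one_{\{\varphi_i > 1/2\}}$. By (\textbf{E}) once again, outside of $H$ the integer $u - \sum_i \one_{A_i}$ has absolute value at most $(3m + 1)\beta < 1$. \end{myproof}

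\subsection{Heavy Points} \label{heavy}

Fix a family $I$. By (\textbf{E}) and (\textbf{H}), on $H_I$ we have \[u = \sum_{i \in I} \varphi_i + \chi, \qquad \chi = -\sum_{S \subseteq I, \, |S| \ge 2} (-1)^{|S|}E_Su.\] The function $\chi$ is invariant under a subgroup of finite index in $G_I$.

Let $i \in I$. The product of the $\Delta_{v_j}$ with $j \in I \setminus \{i\}$ annihilates every term on the right except possibly $\varphi_i$. So it maps $\varphi_i$ to a function which is integer-valued on $H_I$. Choose a vector $z_i$, not parallel to $v_i$, which lies in $\Z v_i + \Z v_j$ for all $j \in I \setminus \{i\}$. On functions of period $v_i$, the operator $\Delta_{z_i}$ acts as a multiple of each such $\Delta_{v_j}$. Hence, $\Delta_{z_i}^{|I| - 1}\varphi_i$ is integer-valued on $H_I$ as well.

Thus, as we walk from any point of $H_I$ in steps of $z_i$, the values of $\varphi_i$ follow a real polynomial modulo $1$. By Weyl's theorem, such a sequence is either periodic modulo $1$, or else equidistributed modulo $1$ along every arithmetic progression. Let $W_i \subseteq H_I$ be the set of starting points of the second kind. It is measurable, of finite measure, and invariant under $v_i$ and $z_i$.

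The second kind cannot be ruled out by linear algebra alone. For example, the function $\{\alpha x\} + \{\alpha y\} - \{\alpha(x + y)\}$ on $\Z^2$ takes only the values $0$ and $1$, where the braces denote fractional parts. Here we must use the fact that tiles do not overlap.

\begin{lemma} \label{wild} Each set $W_i$ has measure zero. \end{lemma}

\begin{myproof} Define two functions on $Y$ by \[g_i(T) = K_{v_i}u_T(0) \qquad \text{and} \qquad h_i(T) = K_{v_i}(\varphi_i)_T(0).\] By (\textbf{K}), we have $g_i \le 1$. By Fatou's lemma, the lower limit of the averages of $g_i$ along $v_i$ is at least $h_i$.

Start at a point of $W_i$ and walk in steps of $z_i$. The values of $\varphi_i$ lie in $[0, 1]$, and so they have upper limit $1$ along every arithmetic progression. Apply Lemma \ref{peak} with $w = z_i$ and $w' = kz_i$ to each residue class of steps modulo $k$. We find that the average of $h_i$ along the walk is at least $1$.

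Integrate both observations over $W_i$, using its invariance and Fatou's lemma. We arrive at \[\int_{W_i} g_i \, d\nu \ge \int_{W_i} h_i \, d\nu \ge \nu(W_i).\] Therefore, $g_i = 1$ on $W_i$.

Let $j \in I \setminus \{i\}$. The lines $\R v_i$ and $\R v_j$ meet only at the origin, and so (\textbf{K}) gives $g_i + g_j - u \le 1$. It follows that $u = 1$ on $W_i \cap W_j$.

On the other hand, these intersections cover $W_i$. Indeed, start at a point of $H_I$ which lies in no $W_j$ with $j \neq i$. Walk along a positive multiple of $z_i$ which preserves $\chi$ and lies in all of the lattices $\Z v_j + \Z z_j$. Then each $\varphi_j$ with $j \neq i$ is periodic modulo $1$ along the walk. So is $\varphi_i = u - \chi - \sum_{j \neq i} \varphi_j$, and our point is not in $W_i$.

We conclude that $u = 1$ on $W_i$. Averaging along $v_i$, also $\varphi_i = 1$ there. This contradicts equidistribution unless $W_i$ has measure zero. \end{myproof}

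\begin{myproof}[Proof of Theorem \ref{wt}] Notice first that, for $i \in I$, we have $u = \varphi_i$ at the points of $H_I$ where $\varphi_i \in \{0, 1\}$. This is because $u$ and $\varphi_i$ have equal integrals over every $v_i$-invariant set of finite measure.

Consider a typical $T$. By Lemma \ref{ll}, the points $t \in T$ with $T - t$ light split into $m$ sets, with periods $v_1$, $\ldots$, $v_m$. For each family $I$, the points $t$ with $T - t \in H_I$ form a locally finite $G_I$-invariant set. This is a finite union of cosets of $G_I$.

By Lemma \ref{wild}, we can subdivide them into finitely many cosets of a smaller lattice so that, on each one, $\chi_T$ is constant and all $(\varphi_i)_T$ with $i \in I$ are constant modulo $1$. Consider one of these cosets. If some $(\varphi_i)_T$ is integer-valued on it, then $\one_T$ coincides with $(\varphi_i)_T$ there. Otherwise, all $(\varphi_i)_T$ take their values in $(0, 1)$, and so they are constant, and so is $\one_T$. Either way, the part of $T$ in this coset has a period. Thus $T$ is weakly periodic.

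Every orbit closure carries an invariant probability measure, and so it contains a weakly periodic tiling. A minimal tiling is then a limit of translates of a weakly periodic one. Along a subsequence, each of the finitely many parts converges to a set with the same period. The limits remain disjoint by uniform separation. \end{myproof}

\section{Quasi-Periodicity} \label{quasi}

Two steps separate us from Theorem \ref{mt}. Section \ref{rebuild} produces a quasi-periodic tiling, and Section \ref{strips} shows that every quasi-periodic tiling is of the required form.

\subsection{Rebuilding a Tiling} \label{rebuild}

\begin{lemma} \label{rb} Let $\varphi$ be a tame comb which is the indicator of a set. Then $f * \varphi = f * \varphi'$ for some finite sum $\varphi'$ of indicators of translated lattices. \end{lemma}

\begin{myproof} We use the notation of Lemma \ref{lines}. Call $x + \Z w_k$ a \emph{track} when $U_{n, k}(x) \neq 0$ for some $n \in \cF$. Call $y + \Z\eta$ a \emph{ladder} when $N_\eta(y) \neq 0$. Two distinct tracks share at most one point, and so do two distinct ladders.

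There are finitely many ladders, since each $N_\eta$ is an integer comb. All but finitely many of the bundles along a track are nonempty. So the heights of a track form a ladder. Furthermore, there are finitely many tracks, since a horizontal band of fixed width holds a bounded number of nonempty bundles. By Lemma \ref{lines}, each $U_n$ with $n \in \cF$ is a linear combination of the indicators of the tracks, and $N$ is a linear combination of the indicators of the ladders.

On each ladder $J$, choose a height $y_J$ which lies on no other ladder and at which no two tracks meet. Let $\eta$ be the step of $J$. To each nonempty bundle at a point $x$ of height $y_J$, we assign a vector $w(x)$ of height $\eta$. If $x$ lies on a track, then the ladder of this track must be $J$, and we let $w(x)$ be the step of the track. Otherwise, the bundle is flat, and we let $w(x)$ be any $w_k$ of height $\eta$.

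Let $\varphi'$ be the sum of all translates of these finitely many bundles by the integer multiples of their assigned vectors. Each bundle consists of finitely many cosets of $\Z v$. So $\varphi'$ is a finite sum of indicators of translated lattices.

The mass function of $\varphi'$ is $\sum_J N(y_J)\one_J = N$. For $n \in \cF$, its $n$-th bundle coefficient is $\sum_x U_n(x)\one_{x + \Z w(x)}$. By the choice of the heights $y_J$, this is $U_n$. Hence, $f * \varphi' = f * \varphi$. \end{myproof}

By Theorem \ref{wt}, our tile admits a weakly periodic tiling. Merging some of the parts and passing to multiples, we can make their periods pairwise independent over $\Q$. The product of the corresponding differences annihilates the tiling, and so every part is tame by Lemma \ref{tame}(b).

Rebuild each part by Lemma \ref{rb}, and let $u'$ be the sum of the results. This is a nonnegative integer comb with $f * u' = 1$. So it takes no value greater than $1$, and it is the indicator of a quasi-periodic tiling.

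\subsection{Incommensurable Lattices} \label{strips}

Let $T$ be any quasi-periodic tiling. Two lattices are \emph{commensurable} when their intersection is a lattice, or, equivalently, when their sum is discrete. Grouping commensurable lattices together, write $T = T_1 \sqcup \cdots \sqcup T_r$. Here, $T_c$ is a nonempty finite union of cosets of a lattice $L_c$, and the $L_c$ are pairwise incommensurable. Let $\Omega_c = \Omega + T_c$.

When $r = 1$, there is nothing more to do. Suppose that $r \ge 2$. We meet our second instance of irrationality forcing flatness.

\begin{lemma} \label{strip} After a rotation, $\Omega_c = \R \times S_c$ up to measure zero for all $c$. Furthermore, the heights of the vectors of $L_1$, $\ldots$, $L_r$ generate a discrete subgroup of $\R$. \end{lemma}

\begin{myproof} Let $c \neq c'$. The set of all $z$ with $|\Omega_c \cap (\Omega_{c'} + z)| = 0$ is closed, contains $L_c + L_{c'}$, and is not the whole plane. So the closure of $L_c + L_{c'}$ is a proper non-discrete closed subgroup. It contains a line, which we make horizontal, and its heights form a discrete group. In particular, $L_c$ contains a nonzero horizontal vector.

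Let $\lambda(y)$ be the density of $\Omega_c$ on the line of height $y$. This function has some period $\eta$. Since $\Omega_c$ is almost disjoint from every horizontal translate of $\Omega_{c'}$, Fubini's theorem shows that $\lambda$ vanishes on a set of positive measure.

The periodic functions $\one_{\Omega_1}$, $\ldots$, $\one_{\Omega_r}$ sum to $1$. So each nonzero frequency of $\one_{\Omega_c}$ belongs to the duals of two of our lattices. By incommensurability, these frequencies lie on finitely many lines through the origin. Thus $\one_{\Omega_c} - \lambda$ is a sum of $p \ge 1$ locally square-integrable functions, possibly zero, each of which is constant in some non-horizontal direction.

Given a real $\alpha$, take one difference in each of these directions, with a vector of height $\alpha$. We find that $\Delta_\alpha^p\lambda$ is integer-valued almost everywhere.

Let $Z$ be the set of all $y$ such that $\lambda$ is an integer at each of $y$, $y + \alpha$, $\ldots$, $y + (p - 1)\alpha$. It has positive measure when $\alpha$ is small. Also, $Z + \alpha \subseteq Z$ up to measure zero. Choose a small $\alpha$ with $\alpha/\eta$ irrational. By the ergodicity of irrational rotations, $Z$ has full measure. So $\lambda \in \{0, 1\}$ almost everywhere, and $\Omega_c$ is a union of horizontal lines.

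By symmetry, so is $\Omega_{c'}$. A set which is neither null nor of full measure cannot be a union of lines in two different directions. Hence, all pairs $c \neq c'$ yield the same direction, and the lemma follows. \end{myproof}

\begin{myproof}[Proof of Theorem \ref{mt}] By Lemma \ref{strip}, we can choose vectors $w_c \in L_c$ of one and the same height $\eta > 0$, as well as vectors $(a_c, 0) \in L_c$ with $a_c > 0$. It remains to show that the $a_c$ are commensurable. Then $v = (a, 0)$ will do, for any common multiple $a$.

Let $N_c(y)$ be the number of points of $T_c$ at height $y$, counted modulo $(a_c, 0)$. View $N_c$ and $\one_{S_c}$ as functions on the circle $\R/\eta\Z$, and periodise $f_0$ onto the same circle. Integrating $f * \one_{T_c}$ over one horizontal period gives $f_0 * N_c = a_c\one_{S_c}$. Therefore, \[a_c \cdot (\one_{S_c} * N_{c'}) = f_0 * N_c * N_{c'} = a_{c'} \cdot (\one_{S_{c'}} * N_c).\] Both expressions in parentheses are integer-valued and not almost everywhere zero. So $a_c/a_{c'}$ is rational. \end{myproof}

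\section{Applications} \label{app}

The first two applications give conditions under which we can achieve $r = 1$ in Theorem \ref{mt}. The third one is algorithmic.

\subsection{Connected Tiles} \label{conn}

Connectedness means little if we may add sets of measure zero freely. So, as in \cite{GK}, we tie it to the interior. Our hypothesis covers both the connected open sets and the connected closures of open sets.

\begin{corollary} \label{cc} Let $\Omega \subseteq \R^2$ be a bounded measurable tile which is connected and contained in the closure of its interior. Then it admits a periodic tiling. \end{corollary}

\begin{myproof} Take $T$ as in Theorem \ref{mt}, with $v$ horizontal and $r \ge 2$ nonempty parts. The heights of $\Omega$ form an interval; let $J$ be its interior. The heights of the interior points of $\Omega$ form a dense open subset $J'$ of $J$. When $t \in T_c$, almost all of $J' + y(t)$ lies in $S_c$. So the intervals $J + y(t)$ and $J + y(t')$ are disjoint whenever $t$ and $t'$ belong to different parts.

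Let $I$ be a connected component of the union of the intervals $J + y(t)$ with $t \in T_1$. This union is periodic and not all of $\R$, and so $I$ is bounded. Each interval $J + y(t)$ with $t \in T$ is either contained in $I$ or disjoint from it. The tiles of the first kind tile the strip $\R \times I$, with the period $v$. Stacking copies of this strip gives a periodic tiling. \end{myproof}

\subsection{Finite Local Complexity} \label{flc}

A tiling $T$ has \emph{finite local complexity} when $T - T$ is locally finite.

\begin{corollary} \label{fc} A bounded measurable planar tile admits a periodic tiling if and only if it admits a tiling of finite local complexity. \end{corollary}

\begin{myproof} One direction is clear. For the other, notice that finite local complexity passes to the orbit closure. So we can assume that $T$ is also weakly periodic. Since any two points of $T$ are joined by a chain of bounded steps within $T$, it lies in a coset of a finitely generated group $A$. Carry out the construction of Section \ref{rebuild} on $T$.

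Consider a track of step $w'$ in a part of period $v'$. The bundles along it form a relatively dense subset $P$ of $T$. This subset lies in a coset of $L = A \cap (\Q v' + \Q w')$, which is a lattice commensurable with $\Z v' + \Z w'$. Define $P^*$ and $L^*$ similarly for a second track, possibly in another part. Every point of $P$ is within a bounded distance of $P^*$, and only finitely many such displacements occur. So $P$ is covered by finitely many cosets of $L \cap L^*$, which must therefore be a lattice.

Thus all lattices which come from tracks belong to one class, say the first. If $r \ge 2$, the other classes consist of translates of flat bundles. Each such bundle covers a union of lines within some $\Omega_c$, and so it is horizontal. Its period is then a rational multiple of the vector $v$ of Theorem \ref{mt}, and the height of its step $w(x)$ is a rational multiple of the height of the vector $w_1$ of the same theorem.

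Replace $w(x)$ with the rational multiple of $w_1$ of the same height. This only slides flat bundles horizontally, and so we still have a tiling. All of its lattices are now commensurable. \end{myproof}

\subsection{Decidability} \label{dec}

\begin{corollary} \label{dc} There is an algorithm which, given a bounded semialgebraic set $\Omega \subseteq \R^2$ with real algebraic coefficients, decides whether it tiles the plane by translations. \end{corollary}

In particular, this applies to all finite unions of polygons with algebraic vertices.

\begin{myproof} The first-order theory of the real field is decidable \cite{Ta}. A semialgebraic set has measure zero if and only if it has empty interior, and this is a first-order property. So we can discard the case $|\Omega| = 0$, and compute one disk inside of $\Omega$ and one containing it. We run two searches in parallel.

The first one looks for a positive integer $R$ such that $B_R$ cannot be covered, up to measure zero, by almost disjoint translates of $\Omega$. Our two disks bound the number of translates needed, and so each instance is decidable. By compactness, this search succeeds if and only if $\Omega$ is not a tile.

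The second one runs over all positive integers $n$, $r$, $|F_1|$, $\ldots$, $|F_r|$. It asks for sets $F_c$ and vectors $v$, $w_c$ in $B_n$, with $v \times w_1 = \cdots = v \times w_r \ge 1/n$, such that the functions $g_c = f * \one_{F_c + \Z v + \Z w_c}$ satisfy two conditions. First, $\sum_c g_c = 1$ almost everywhere on $B_{2n}$. Second, if $r \ge 2$, then $g_c(x + sv) = g_c(x)$ for almost all $(x, s) \in B_{2n} \times [0, 1]$.

A computably bounded number of translates is involved, and so each instance is decidable. The ball $B_{2n}$ contains a fundamental domain of each lattice. Hence, the two conditions imply that $\sum_c g_c = 1$ almost everywhere in the plane. Conversely, if $\Omega$ is a tile, this search succeeds by Theorem \ref{mt}. \end{myproof}

\section{Further Work} \label{further}

We finish with two questions which our arguments leave unanswered.

\subsection{All Tilings} \label{all}

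Is every tiling of the plane by a bounded measurable set weakly periodic? This is so for rational polygonal sets \cite{DGGM1}. Theorem \ref{at} and the lemmas of Section \ref{rows} do not require a typical tiling, but Section \ref{weak} does.

The kind of behaviour which it cannot see is exemplified by the function $\one_{x > 0} + \one_{y > 0} - \one_{x + y > 0}$ on $\Z^2$. This is the indicator of a set, and a difference product annihilates it. The set is not weakly periodic, even though all limits of its faraway translates are.

\subsection{Bounds} \label{bounds}

Our alphabet comes from a compactness argument, which gives no control over the vectors of Theorem \ref{at}. Can their number and their lengths be bounded in terms of the diameter and the measure of the tile? For tilings of $\Z^2$, bounds of this kind are given in \cite{GT1}.

\end{document}
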